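\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\SS{\mathcal S}
\def\FF{\mathcal F}
\def\TT{\mathcal T}
\def\CC{\mathcal C}
\def\LL{\mathcal L}
\def\ZZ{\mathcal Z}
\def\ii{\mathrm i}
\def\eps{\varepsilon}
\def\qq{\mathfrak q}
\def\sx{\mathsf x}
\def\sy{\mathsf y}
\def\sz{\mathsf z}
\def\sw{\mathsf w}
\def\one{\mathbf 1}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Growth of Sobolev norms in optimal time\\ for the quintic and higher order NLS on $\T^2$}
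\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the defocusing quintic NLS on $\T^2$ and every $s>1$, we show that the shortest time in which a small solution can reach $H^s$ norm $K$ is $K^{1/(s-1)+o(1)}$. The same holds for all higher odd powers, for data small in any fixed Sobolev norm, and near every plane wave. The proof reduces the equation near a small constant solution to a chain of three-wave interactions, and uses no integrability.
\end{abstract}

\section{Introduction}

Let $p\ge2$ be an integer. On $\T^2=\R^2/(2\pi\Z)^2$, with normalized measure, the defocusing equation
\begin{equation}\label{nls}
-\ii\partial_tu+\Delta u=|u|^{2p}u
\end{equation}
is generated by the Hamiltonian
\[
H=\int_{\T^2}|\nabla u|^2+\frac1{p+1}\int_{\T^2}|u|^{2p+2},
\]
and it also conserves mass and momentum. Smooth data give global smooth solutions, bounded in $H^1$ \cite{Bou93}. The quintic NLS is the case $p=2$. In that case Haus and Procesi \cite{HP} proved that for all $s>1$ and $\delta,K>0$ some solution satisfies $\|u(0)\|_{H^s}\le\delta$ and $\|u(T)\|_{H^s}\ge K$ at some time $T$. Their theorem gives no estimate on $T$. We find the optimal one, at the level of exponents.

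By a \emph{plane wave} we mean a function $\psi=\psi_0e^{\ii j\cdot x}$ with $\psi_0\in\C$, $j\in\Z^2$. The choice $\psi=0$ is allowed.

\begin{theorem}\label{main}
Let $p\geq2$, $s_0\ge s>1$, $\delta>0$, and let $\psi$ be a plane wave. Let $T(K)$ be the infimum of the times $T>0$ for which some smooth solution of \eqref{nls} satisfies
\[
\|u(0)-\psi\|_{H^{s_0}}\le\delta\qquad\text{and}\qquad\|u(T)\|_{H^s}\ge K .
\]
Then
\[
\lim_{K\to\infty}\frac{\log T(K)}{\log K}=\frac1{s-1}.
\]
\end{theorem}

This follows at once from the next two statements. In the first, a single solution serves all $s>1$.

\begin{theorem}\label{cascade}
Fix $p\ge2$, $s_0\ge2$, $\delta,\kappa>0$ and a plane wave $\psi$. For every large $N$ there are a smooth solution of \eqref{nls}, a time $0<T\le N^{1+\kappa}$ and a frequency $|k|\ge N$ such that
\[
\|u(0)-\psi\|_{H^{s_0}}\le\delta,\qquad|\hat u(T,k)|\ge N^{-1-\kappa}.
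\]
\end{theorem}

\begin{proposition}\label{upper}
Let $s>1$ and $\kappa,E>0$. Every smooth solution of \eqref{nls} with $\|u(0)\|_{H^1}\le E$ satisfies
\[
\|u(t)\|_{H^s}\le C(p,s,\kappa,E)\big(\|u(0)\|_{H^s}+(1+|t|)^{s-1+\kappa}\big).
\]
\end{proposition}

The new result is Theorem \ref{cascade}. For integer $s$ the exponent in Proposition \ref{upper} is due to Planchon, Tzvetkov and Visciglia \cite{PTV}. We include a proof because we need real $s$ and the dependence on the datum.

\subsection{Some literature}

Bourgain \cite{Bou00} asked whether Sobolev norms of solutions of the periodic NLS can be unbounded, and how fast they can grow. For the cubic equation on $\T^2$, growth from $\delta$ to $K$ was discovered by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, and Guardia and Kaloshin \cite{GK} made it quantitative. After \cite{HP}, Guardia, Haus and Procesi \cite{GHP} treated all analytic nonlinearities, with $T\le\exp((K/\delta)^c)$. Instability near finite-gap tori is studied in \cite{GHHMP}. Unbounded orbits were found by Hani \cite{Hani} for modified cubic nonlinearities, and in \cite{HPTV} on $\R\times\T^2$.

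The closest work is that of Chen on the cubic equation on $\T^2$. He constructs solutions whose $H^s$ norm tends to infinity \cite{Chen1}. In \cite{Chen2} he announces, with proofs in \cite{Chen3}, a small smooth solution which grows like $t^{s-1+o(1)}$ along a sequence of times, together with the upper bound $t^{s-1}$. His constructions rest on the Birkhoff coordinates of the integrable cubic NLS on the circle, which have no counterpart for $p\ge2$.

In the opposite direction, most plane waves are stable in high Sobolev norms for polynomially long times \cite{FGL,Wil}. We take from these papers the reduction of the zero mode, and from Bernier and Gr\'ebert \cite{BeG} the idea of bounding a small divisor in terms of its \emph{smallest} index.

\subsection{Informal description of the results}

A mode of frequency $N$ which carries a fixed amount of energy has amplitude $N^{-1}$. To move it in a time of order $N$, we need interactions that are only cubic in the high modes. We obtain them from six-wave resonances in which three modes, the \emph{pumps}, are almost frozen. The other three are close to the sides of a right isosceles triangle. This gives a toy model with $O(\log N)$ generations, in which the frequency gains a factor $\sqrt2$ per generation.

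There are two difficulties.

\emph{(i) Each generation must be emptied almost completely.} We alternate a fast heteroclinic connection, triggered by a tiny seed, with a slow one. A degree argument selects parameters for which the orbit lands on all the successive stable manifolds. Generations and slider solutions come from \cite{CKSTT}. The use of delayed triggers in a quadratic circuit is in the spirit of \cite{Tao}.

\emph{(ii) All other modes must stay small.} Along the chain, a Gronwall estimate would lose more than any power of $N$. The dangerous terms create pairs of modes, and they correspond to lattice points on large circles which we cannot control. We make these terms nonresonant instead. Near a constant solution, a small excitation at a low frequency $h$ shifts the frequencies of all modes on the line $k\cdot h=|h|^2$. (Such lines, and the related circles, are familiar from \cite{PP}.) We place each mode that we use on its own line, and call the corresponding $h$ its \emph{anchor}. For generic anchor amplitudes, the only dangerous terms which survive move modes along these lines, and conservation of momentum controls them.

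\subsection{Comparison with the cubic case}

Several features of our toy model also appear in Chen's construction, as described in \cite{Chen2}: the right triangles, the ladder of powers of $1\pm\ii$, small offsets which separate resonances, and groups of low modes tuned at their limiting actions. There the coupling coefficients are prescribed functions of time, produced by an exact one-dimensional solution. Here the couplings are essentially constant, and the anchors take the place of integrability.

In one respect we obtain less. The datum in Theorem \ref{cascade} depends on $N$, and we do \emph{not} prove that a single solution of \eqref{nls} grows like $t^{s-1+o(1)}$. We control the anchors and the pumps only for times polynomial in $N$, whereas an iteration as in \cite{Chen2} needs exact invariant tori.

\subsection{Plan of the paper}

Section \ref{toy} treats the toy model. Section \ref{set} constructs the frequencies. Section \ref{proof} derives the toy model from \eqref{nls} and proves Theorem \ref{cascade}. Proposition \ref{upper} is proved in the Appendix.

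\section{The toy model}\label{toy}

From now on $N$ is large and $\Lambda=\log N$. Constants $C$ do not depend on $N$, and $o(1)$ refers to $N\to\infty$. The number $\rho=\rho(N)>0$, fixed in Section \ref{proof}, satisfies
\begin{equation}\label{rho}
\rho=N^{-o(1)},\qquad\rho\Lambda^j\to0\quad\text{for every }j.
\end{equation}

\subsection{Invariant subspaces}

Let $n_*=\lceil2\log_2N\rceil$. For $0\le n\le n_*$, \emph{generation} $n$ consists of eight modes $Y_i^n,Z_j^n,X_{ij}^n$, $i,j\in\{1,2\}$. We use the same letter for a mode and its amplitude, and put $W_i^n=X_{ii}^{n+1}$. Let $\FF$ be the set of all these \emph{active} modes, and $x\in\C^\FF$ the vector of amplitudes. The set $\TT$ of \emph{triads} consists of
\[
(Y_i^n,Z_j^n;X_{ij}^n)\quad\text{(fast)},\qquad(X_{i1}^n,X_{i2}^n;W_i^n),\ n<n_*\quad\text{(slow)}.
\]
For $\tau=(f_1,f_2;f_3)$ put $\lambda_\tau=\one_{f_3}-\one_{f_1}-\one_{f_2}\in\Z^\FF$.

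We attach a Gaussian integer $v_f$ to each mode: $\pm(1-\ii)^n$ to $Y_1^n,Y_2^n$, then $\pm\ii(1-\ii)^n$ to $Z_1^n,Z_2^n$, and the sum of those of $Y_i^n$ and $Z_j^n$ to $X_{ij}^n$. In every triad,
\begin{equation}\label{triangle}
v_{f_3}=v_{f_1}+v_{f_2},\qquad v_{f_2}=\pm\ii v_{f_1}.
\end{equation}
The following groups of modes are called \emph{blocks}:
\begin{itemize}
\item $y^n=(Y^n,Z^n)$;
\item $x^{<n}$, the modes of the generations before $n$;
\item $x^{>n}$, the modes of the generations after $n$, except $W_1^n,W_2^n$ (here $n\ge-1$).
\end{itemize}
The next lemma implies that the vanishing of a block is preserved by every Hamiltonian built from the triads.

\begin{lemma}\label{comb}
The $\lambda_\tau$ are linearly independent. If $\lambda\ne0$ is an integer combination of them, then $|\lambda|_{\ell^1}\ge3$, and the restriction of $\lambda$ to a block never has $\ell^1$ norm $1$.
\end{lemma}

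\begin{proof}
Write $\lambda=\sum e_\tau\lambda_\tau$. Denote the fast coefficients by $e_{ij}^n$ and the slow ones by $e_i^n$, with $e_i^{-1}=e_i^{n_*}=0$. The entries of $\lambda$ at $Y_i^n$, $Z_j^n$, $X_{ij}^n$ are
\begin{equation}\label{entries}
-e_{i1}^n-e_{i2}^n,\qquad-e_{1j}^n-e_{2j}^n,\qquad c_{ij}^n=e_{ij}^n-e_i^n+\delta_{ij}e_i^{n-1}.
\end{equation}
The $Y^n$ entries and the $Z^n$ entries have the same sum, so the norm on $y^n$ is even. When it is zero, $e_{11}^n=e_{22}^n=-e_{12}^n=-e_{21}^n$. In treating the other blocks we may assume that all their $y$ entries vanish.

Let $l$ be the first generation with a nonzero coefficient. If its $y$ entries vanish, the $c_{ij}^l$ are not all zero and $c_{11}^l+c_{21}^l=c_{12}^l+c_{22}^l$. This proves independence and the claim for $x^{<n}$.

Consider $x^{>n}$. If $e_1^l=e_2^l$ for all $l>n$, its entries come in equal pairs. Otherwise the last $l$ with $e_1^l\ne e_2^l$ gives both $c_{12}^l\ne c_{21}^l$ and $c_{11}^{l+1}\ne c_{22}^{l+1}$.

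Finally $\sum\lambda_fv_f=0$ and $\sum\lambda_f|v_f|^2=0$. So $|\lambda|_{\ell^1}\le2$ forces $\lambda=\one_f-\one_{f'}$ with $v_f=v_{f'}$. Then $f,f'$ lie in the same $y^n$ or are both of type $X$, and in either case $f=f'$.
\end{proof}

Fix $a_0\in[N^{-1/2},1]$. With large constants $b,A$ put
\[
a_n=2^{-n/2}a_0,\qquad\eps=\frac1{b\Lambda},\qquad\alpha=e^{-1/\eps}=N^{-b},\qquad\nu=N^{-A}.
\]
The \emph{parameters} are, for $0\le n<n_*$,
\[
\pi_n=(\beta_n,\Delta_{12}^n,\Delta_{21}^n)\in\R^3,\qquad\pi_n'=(\varphi_n-\tfrac{3\pi}8,\Delta_1^n,\Delta_2^n)\in\R^3,\qquad\mathsf s_{n+1}\in\C^2 .
\]
They range over closed balls centred at $0$, of radii $r_1$, $r_2$ and $\nu^{1/3}$. Call $\Pi$ the product of these balls, and put $\pi_{n_*}=\pi'_{n_*}=0$. The coupling and detuning $(g_\tau,\Delta_\tau)$ of a triad are $(1,0)$ for $(Y_i^n,Z_i^n;X_{ii}^n)$, $(\tan\varphi_n,a_n\Delta_{ij}^n)$ for the other fast triads, and $(\eps,\eps a_n\Delta_i^n)$ for the slow ones. The initial datum is
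\begin{equation}\label{datum}
X_{11}^0=X_{22}^0=a_0,\qquad Y^0=Z^0=\tfrac12\alpha a_0(1+\beta_0,1-\beta_0),\qquad Y^n=\mathsf s_n\quad(n\ge1),
\end{equation}
with all other modes zero.

\begin{definition}[Approximate orbit]\label{approx}
An approximate orbit consists of $C^1$ functions $x(t)$, $G_\tau(t)$, with $x(0)$ given by \eqref{datum} and $G_\tau(0)=-g_\tau$. As long as
\begin{equation}\label{range}
|x|\le\Lambda a_0,\qquad\int_0^t|x|\le\Lambda^4,\qquad t\le\Lambda^4/a_{n_*},
\end{equation}
they are defined and satisfy the following.
\begin{itemize}
\item[(a)] $\dot x$ is the sum of an error $E$ and of one contribution from each triad, whose components at $f_1,f_2,f_3$ are
\[
-\bar G_\tau x_{f_3}\bar x_{f_2},\qquad-\bar G_\tau x_{f_3}\bar x_{f_1},\qquad G_\tau x_{f_1}x_{f_2}.
\]
If $\mathcal B$ is a block or all of $\FF$, then $|E_{\mathcal B}|\le\rho|x||x_{\mathcal B}|+\nu$.
\item[(b)] $|G_\tau|=g_\tau(1+O(\rho))$ and $\dot G_\tau/G_\tau=-\ii\Delta_\tau+O(\rho(|x|+a_{n_*}))$.
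\item[(c)] There are real $e_\tau(t)$ with $|x_f(t)|^2=|x_f(0)|^2+\sum_\tau e_\tau(t)\lambda_{\tau,f}+O(\nu)$ for all $f$.
\end{itemize}
\end{definition}

We record three consequences of (c) alone. By \eqref{entries}, up to $O(\nu)$, the sum $|X_{i1}^n|^2+|X_{i2}^n|^2+|Y_i^n|^2$ changes by $e_i^{n-1}-2e_i^n$, and $|X_{1j}^n|^2+|X_{2j}^n|^2+|Z_j^n|^2$ changes by $e_j^{n-1}-e_1^n-e_2^n$. In particular $e_i^{n-1}=a_n^2+O(|x^{<n}|^2+\alpha^2a_n^2)$ for $1\le n\le n_*$. Hence
\begin{gather}
\sum_n2^n\big(|X_{i1}^n|^2+|X_{i2}^n|^2+|Y_i^n|^2\big)=a_0^2(1+O(\alpha^2)),\qquad i=1,2,\label{rows}\\
|X_{11}^n|^2+|X_{21}^n|^2-|X_{12}^n|^2-|X_{22}^n|^2=O(|x^{<n}|^2+|y^n|^2+\alpha^2a_n^2),\label{cols}\\
e_\tau=e_\tau^*+O(|x|^2+\alpha^2).\label{extent}
\end{gather}
Here $e^*_\tau=0$ in generation $n_*$. In generation $n<n_*$ it equals $-a_{n+1}^2$ for $(Y_i^n,Z_i^n;X_{ii}^n)$ and $a_{n+1}^2$ for the other triads.

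\subsection{Heteroclinic connections}

Suppose that $y=(Y,Z)\in\C^2\times\C^2$ solves
\begin{equation}\label{pair}
\dot Y=B\bar Z+E_1,\qquad\dot Z=B^T\bar Y+E_2,
\end{equation}
with $B(t)$ invertible. Write $B=PU$ with $P$ positive and $U$ unitary, and put $\xi^\pm=Y\pm U\bar Z$. Then $|\xi^+|^2+|\xi^-|^2=2|y|^2$ and
\begin{equation}\label{xi}
\dot\xi^\pm=\pm P\xi^\pm+O(|\dot U||y|+|E|).
\end{equation}
Identify $\C^2$ with the quaternions and put $\qq=\xi^+(\xi^-)^{-1}$. Its imaginary part $\im\qq$ lies in $\R^3$, and
\begin{equation}\label{req}
\re\qq=(|Y|^2-|Z|^2)/|\xi^-|^2 .
\end{equation}
We call $\{|\qq|\le\frac12\}$ the \emph{cone}. Assume that the spectrum of $P$ lies in $[P_-,P_+]$, and that $|\dot U|$ and $|E|/|y|$ are at most $P_-/100$. Then \eqref{xi} gives
\begin{equation}\label{cone}
-2P_+\le\tfrac d{dt}\log|\xi^-|\le-0.9P_-\ \text{ in the cone},\qquad\tfrac d{dt}|\qq|>0\ \text{ on its boundary}.
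\end{equation}
So the first time at which the boundary is reached depends continuously on the orbit. All stopping times below are continuous for the same reason: they are strict crossings.

\begin{lemma}\label{exit}
Consider \eqref{pair} with $E=0$ and $B=B(V)$ smooth, coupled to $\dot V=\ii\Delta_\pi V+Q(y)$ in $\C^d$. Here $Q$ is quadratic, and $\Delta_\pi$ is real, diagonal and linear in $\pi\in\R^3$. Let $(y_\pi,V_\pi)$ be solutions with $|Y|=|Z|\neq0$, smooth in $\pi$. Assume that:
\begin{itemize}
\item[(i)] $(y_0,V_0)\to(0,V_\infty)$ as $t\to+\infty$, and $B$ is invertible on the torus $\{|V_j|=|V_{\infty,j}|\}$;
\item[(ii)] the derivative of $(y_\pi,V_\pi)$ at $\pi=0$ in any nonzero direction grows exponentially as $t\to+\infty$.
\end{itemize}
If $T$ is large and then $r$ is small, $y_\pi(T)$ is interior to the cone for $|\pi|\le r$. If $\pi\ne0$, the orbit later reaches the boundary. The value of $\im\qq$ at the first such time defines a map $\{|\pi|=r\}\to\R^3\setminus0$ of degree $\pm1$.
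\end{lemma}

\begin{proof}
Add the equation $\dot\pi=0$. Near the torus and $\pi=0$, the invariant manifold $\{y=0\}$ is normally hyperbolic. By the stable manifold theorem \cite{HPS}, the points whose forward orbits stay near it and tend to it form a $C^1$ graph $\xi^+=\Phi(\xi^-,V,\pi)$, with $|\Phi|\le|\xi^-|/10$. Along the orbit $(y_0,V_0)$, vectors tangent to the graph grow subexponentially. Since $|Y|^2-|Z|^2$ is conserved, it vanishes on the graph. Hence, along our solutions,
\[
\Sigma=(\xi^+-\Phi)(\xi^-)^{-1}
\]
is purely imaginary. At time $T$, the map $\pi\mapsto\Sigma\in\R^3$ vanishes at $0$, and its differential there is injective by (ii). So it is a local diffeomorphism.

While an orbit is in the cone, $y$ decays exponentially, $\dot U=O(|\pi|+|y|^2)$ is small, and \eqref{cone} applies. An orbit which never reaches the boundary therefore lies on the graph, which forces $\pi=0$. For $\pi\ne0$, $\Sigma$ stays nonzero up to the exit time, and there $|\Sigma-\qq|\le\frac1{10}$ and $|\qq|=\frac12$. This is a homotopy from $\Sigma(T)$ to the exit map.
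\end{proof}

The lemma is uniform in further parameters ranging over a compact set. We apply it to two systems.

The \emph{fast system}, with $\pi=(\beta,\Delta_{12},\Delta_{21})$, $\Delta_{ii}=0$, $g_{ii}=1$ and $g_{12}=g_{21}=\gamma=\tan\varphi$, is
\begin{equation}\label{fast}
\dot Y=B\bar Z,\quad\dot Z=B^T\bar Y,\quad B=(g_{ij}X_{ij}),\qquad\dot X_{ij}=\ii\Delta_{ij}X_{ij}-g_{ij}Y_iZ_j .
\end{equation}
We take the solution such that, as $t\to-\infty$,
\begin{equation}\label{past}
X=\mathrm{Id}+O(e^{2t}),\qquad e^{-t}Y,\ e^{-t}Z=2\cos\varphi\,(1+\beta,1-\beta)+O(e^{2t}).
\end{equation}
A contraction argument for $X$ and $e^{-t}(Y\pm\bar Z)$, integrated from $-\infty$, shows that it exists, is unique and is smooth in the parameters. For $\pi=0$ it is $Y_i=Z_j=\sy$, $X_{ii}=\sx$, $X_{12}=X_{21}=\sz$, where
\[
\sy=\cos\varphi\sech t,\qquad\sx=1-\cos^2\varphi\,(1+\tanh t),\qquad\sz=-\sin\varphi\cos\varphi\,(1+\tanh t).
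\]

The \emph{slow system}, with parameter $\pi'=(\varphi-\frac{3\pi}8,\Delta_1,\Delta_2)$, starts from the endpoint of this connection:
\begin{equation}\label{slow}
\begin{gathered}
\dot X_{i1}=-W_i\bar X_{i2},\qquad\dot X_{i2}=-W_i\bar X_{i1},\qquad\dot W_i=\ii\Delta_iW_i+X_{i1}X_{i2},\\
X_{ii}(0)=-\cos2\varphi,\qquad X_{12}(0)=X_{21}(0)=-\sin2\varphi,\qquad W(0)=0 .
\end{gathered}
\end{equation}
It has the form \eqref{pair}, with the two columns of $X$ in place of $Y,Z$ and $B=-\mathrm{diag}(W)$. For $\pi'=0$ we have $\sqrt2|X_{ij}|=\sech(t/\sqrt2)$ and $\sqrt2|W_i|=\tanh(t/\sqrt2)$.

\begin{lemma}\label{transv}
The slow system satisfies the hypotheses of Lemma \ref{exit}. So does the fast system, for $\varphi$ near $3\pi/8$.
\end{lemma}

\begin{proof}
Only (ii) needs proof. In the slow system
\[
|X_{11}|^2-|X_{12}|^2=\cos4\varphi,\qquad\im(X_{i1}X_{i2}\bar W_i)=-\tfrac12\Delta_i|W_i|^2 .
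\]
Differentiate at $\pi'=0$ in a nonzero direction. One of the right-hand sides has a nonzero limit as $t\to\infty$. Every term on the left contains an exponentially small factor $X$. This gives (ii).

In the fast system, denote by $\partial$ the derivative in the direction $(\beta,\Delta_{12},\Delta_{21})$. Put $\Delta_\pm=\frac12(\Delta_{12}\pm\Delta_{21})$, $\sw=\sx-\gamma\sz\ge1$, and
\begin{align*}
A_1&=\tfrac12\re\partial(Y_1-Y_2+Z_1-Z_2),&C_1&=\tfrac12\re\partial(X_{11}-X_{22}),\\
A_2&=\tfrac12\im\partial(Y_1-Y_2-Z_1+Z_2),&C_2&=\tfrac12\im\partial(X_{12}-X_{21}),\\
A_3&=\tfrac14\im\partial(Y_1+Y_2+Z_1+Z_2),&C_3&=\tfrac12\im\partial\textstyle\sum g_{ij}X_{ij}.
\end{align*}
Since $\sx+\gamma\sz=-\tanh t$, the linearized equations give
\begin{align*}
\dot A_1&=\sw A_1+2\sy C_1,&\dot C_1&=-\sy A_1,\\
\dot A_2&=\sw A_2+2\gamma\sy C_2,&\dot C_2&=-\gamma\sy A_2+\Delta_-\sz,\\
\dot A_3&=A_3\tanh t+\sy C_3,&\dot C_3&=-2(1+\gamma^2)\sy A_3+\gamma\Delta_+\sz .
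\end{align*}

If $\beta\ne0$, the ratio $m=-C_1/A_1$ starts from $0^+$ at $-\infty$ and solves $\dot m=\sy-\sw m+2\sy m^2$. At $\varphi=3\pi/8$,
\[
\sw-3\sy\ge1+2^{-1/2}-(9\cos^2\varphi+\tfrac12)^{1/2}>0.3 .
\]
So $0<m<1$ for all $t$, also for nearby $\varphi$. Then $\dot A_1/A_1\ge\sw-2\sy$, and $A_1$ grows exponentially.

Next, $Q_2=\sz A_2-\sy C_2$ is $O(e^{3t})$ at $-\infty$ and solves $\dot Q_2=\sw Q_2-\Delta_-\sy\sz$. As $\sy\sz<0$, it grows exponentially if $\Delta_-\ne0$.

Finally, $Q_3=\sy(2A_3\tanh t+\sy C_3)$ vanishes at $-\infty$ and $\dot Q_3=\gamma\Delta_+\sy^2\sz$. If $\Delta_+\ne0$, it has a nonzero limit at $+\infty$, so $|A_3|+|C_3|\ge ce^t$.
\end{proof}

\subsection{Existence of a slider solution}

We impose the landing conditions one after another, using a variant of the Poincar\'e--Miranda theorem.

\begin{lemma}\label{degree}
Let $\ZZ_0=\prod_{j=1}^J\mathbb B_j$, where $\mathbb B_j\subset\R^{d_j}$ is a closed ball or cube. Let $F_j:\ZZ_{j-1}\to\R^{d_j}$ be continuous, and $\ZZ_j=F_j^{-1}(0)$. Suppose that on $\ZZ_{j-1}\cap\{\omega_j\in\partial\mathbb B_j\}$ the map $F_j$ is homotopic, through nonvanishing maps, to $\omega\mapsto\Gamma_j(\omega_j)$, where $\Gamma_j:\partial\mathbb B_j\to\R^{d_j}\setminus0$ has nonzero degree. Then $\ZZ_J\ne\emptyset$.
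\end{lemma}

\begin{proof}
By Borsuk's homotopy extension theorem, $F_j$ extends to the whole face $\{\omega_j\in\partial\mathbb B_j\}$ as a nonvanishing map homotopic to $\Gamma_j$. Extend this map and the homotopy to $\ZZ_0$ by Tietze's theorem, keeping the values of $F_j$ on $\ZZ_{j-1}$. The extended map $(F_1,\dots,F_J)$ has degree $\prod\deg\Gamma_j\ne0$. It therefore has a zero, which lies in each $\ZZ_j$ by induction.
\end{proof}

\begin{proposition}\label{slider}
There are $r_1,r_2>0$ and $b\ge4$ such that the following holds for every large $A$, and then every large $N$. Let $D:[-1,1]^\TT\times\Pi\to\R^\TT$ be continuous, with $\pm D_\tau>0$ where the coordinate $\iota_\tau\in[-1,1]$ equals $\pm1$. Suppose that each zero of $D$ carries an approximate orbit, with $(x,G)$ jointly continuous in time and parameters. Then one of these orbits satisfies \eqref{range} up to a time $t\le\Lambda^3/a_{n_*}$ at which
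\[
|X_{11}^{n_*}|\ge\tfrac34a_{n_*},\qquad|x|_{\ell^1}\le3a_{n_*}.
\]
\end{proposition}

\begin{proof}
The constants are chosen in the following order. First take $T_1$ large and $r_2$ small, as in Lemma \ref{exit} for the slow system. Let $T_2$ exceed all exit times for $|\pi'|=r_2$. Then take $T_0$ large and $r_1$ small, as in Lemma \ref{exit} for the fast system. Finally take $M$, $b$, $A$ large, in this order. Put $\ell_n=M^n\alpha^{1/3}$, so that $\ell_n\le\alpha^{1/4}$.

The first map in Lemma \ref{degree} is $D$, which is homotopic to $\iota$ on the boundary of the cube. For each $n<n_*$ we define three more maps, associated with $\pi_n$, $\pi_n'$ and $\mathsf s_{n+1}$. Write $\xi_n^\pm$ for the variables \eqref{xi} of $y^n$, with $B=(-\bar G_{ij}X_{ij}^n)$.

The induction hypothesis is that, where all earlier maps vanish, there are continuous times $0=t_0<\dots<t_n$ with the following properties. For $l<n$ we have $t_{l+1}-t_l\le C\Lambda^2/a_l$, and $|x|\le3a_l$ on $[t_l,t_{l+1}]$. Moreover
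\begin{equation}\label{ind}
\begin{gathered}
|x^{<n}(t_n)|\le2\ell_{n-1}a_{n-1},\qquad|x^{>n-1}|\le10\alpha a_n\ \text{ on }[0,t_n],\\
\xi_n^+(t_n)=\alpha a_n(1+\beta_n,1-\beta_n),\qquad|\xi_n^-(t_n)|\le\alpha a_n .
\end{gathered}
\end{equation}
This holds for $n=0$, and it keeps the orbit strictly inside the range \eqref{range}. By \eqref{rows} it implies $|X_{ii}^n(t_n)|=a_n(1+O(\rho))$. For $n=n_*$ it gives the proposition.

\medskip\noindent\emph{Step 0: rescaling.}
Divide all amplitudes by $a_n$, and use the time $a_n(t-t_n)+\log(\alpha/(4\cos\varphi_n))$, again called $t$. The step thus starts at $t=-1/\eps+O(1)$. Drop the index $n$ from $y,X,W$. Multiply $Z_j,X_{ij},W_i$ by constant phases so that $X_{ii}>0$ at the start and, by (b),
\[
G_{ij}=-g_{ij}e^{-\ii\Delta_{ij}t}+O(\rho\Lambda^2),\qquad G_i=\eps\big(e^{-\ii\eps\Delta_it}+O(\rho\Lambda^2)\big)
\]
for the fast and slow triads of generation $n$. This does not change $\xi_n^\pm$ or $\xi_{n+1}^\pm$. While $|x|\le3$, (a) gives
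\begin{align}
\tfrac d{dt}|x^{<n}|&\le C(\eps|X|+|x^{<n}|+\rho)|x^{<n}|+N^4\nu,\label{old}\\
\tfrac d{dt}|x^{>n}|&\le C(|W|+|x^{>n}|+\rho|x|)|x^{>n}|+N^4\nu.\label{new}
\end{align}
Inequality \eqref{new} also holds before the start of the step. There its coefficient has integral $o(1)$ by \eqref{ind}, since $W$ and $x^{>n}$ are parts of $x^{>n-1}$. Gronwall's inequality gives, for $t\le T_2/\eps$,
\begin{equation}\label{apriori}
|x^{<n}|\le C_*\ell_{n-1},\qquad|x^{>n}|\le\nu^{1/3}N^{3+CbT_2}\le\nu^{1/4},
\end{equation}
with $C_*$ independent of $M,b,A$. The quantity $|y|^2+2|X|^2+4|W|^2$ starts at $4+o(1)$ and has derivative $O(\rho)$. So the bound $|x|\le3$ persists, here and in Step 2.

\medskip\noindent\emph{Step 1: the fast connection.}
The functions $y$ and $\hat X_{ij}=e^{\ii\Delta_{ij}t}X_{ij}$ solve \eqref{fast}, up to the slow terms and small errors. For $t\le-C$, a continuity argument starting from \eqref{ind} gives
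\begin{gather*}
|y|\le Ce^t,\qquad|\hat X-\mathrm{Id}|+|W|+\big|\tfrac d{dt}\,e^{-t}(Y+\bar Z)\big|\le Ce^{2t}+\rho\Lambda^4,\\
e^{-t}|Y-\bar Z|\le C(e^{2t}+\rho\Lambda^4+\alpha^2e^{-2t}).
\end{gather*}
Hence every limit as $N\to\infty$ satisfies \eqref{fast} and \eqref{past}. So on bounded intervals $(y,\hat X)$ is $o(1)$-close to the fast solution with the same parameters, uniformly in $n$ and in all parameters.

Stop at the first $t\ge T_0$ at which $y$ reaches the boundary of its cone, or at $T_1/\eps$ if that comes first. Let $F$ be the value of $\im\qq$ at this time.

Until then \eqref{cone} holds with $P_-=0.9\sech(\eps t/\sqrt2)$ and $P_+=3$. Indeed, as long as it holds, $\int_{T_0}^t|y|^2\le C(T_1)|y(T_0)|^2$ is small. So $(X,W)$ stays as close as we wish to the solution of \eqref{slow} with $\pi'=0$, at time $\eps t$. As $\tan\frac{3\pi}8=1+\sqrt2$, the antidiagonal of $B$ dominates, and its singular values lie strictly between $P_-$ and $P_+$ whatever the phases. Also $\dot B=O(r_1+|y|^2+\eps)$ is small, and $|y|\ge c\,\alpha^{6T_1}\gg\nu^{1/4}$, so the errors are negligible.

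By (c), $|Y|^2-|Z|^2=O(N^4\nu^{2/3})$, so $\re\qq=o(1)$ by \eqref{req}. Therefore $F=0$ implies that $y$ stays in the cone up to $T_1/\eps$, and then
\begin{equation}\label{ysmall}
|y(T_1/\eps)|\le\alpha .
\end{equation}
For $|\pi_n|=r_1$, the map $F$ is $o(1)$-close to the exit map of Lemma \ref{exit}. Deforming $\varphi_n$ to $3\pi/8$ gives the homotopy required in Lemma \ref{degree}.

From now on let $F=0$. Then $\pi_n=o(1)$, since a limit orbit with $\pi\ne0$ leaves the cone in finite time. Moreover $\int_t^{T_1/\eps}|y|^2\le Ce^{-ct}$ for $t\ge T_0$. It follows that $(X,W)(T_1/\eps)$ is $o(1)$-close to the solution of \eqref{slow} with parameter $\pi_n'$ at time $T_1$.

\medskip\noindent\emph{Step 2: the slow connection.}
Let $\xi_X^\pm$ and $\qq_X$ be the cone variables of the two columns of $X$. Let $t'$ be the first time after $T_1/\eps$ at which one of the following occurs:
\[
\text{(I) }\ |\qq_X|=\tfrac12,\qquad\text{(II) }\ |\xi_X^-|=\ell_n,\qquad\text{(III) }\ |\xi_{n+1}^+|=3\alpha .
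\]
We claim that up to $t'$, \eqref{cone} holds for $X$ in the time $\eps t$, with $P_-=0.6$ and $P_+=0.8$. As long as it does, $t\le C\Lambda^2$ and $\int_{T_1/\eps}^t\eps|X|\le C|X(T_1/\eps)|$, which is small because $T_1$ is large. This has three consequences.

First, \eqref{old} extends the first bound in \eqref{apriori}, after doubling $C_*$. Also \eqref{ysmall} and Gronwall's inequality give $|y|\le\alpha^{1/2}$.

Second, let $\varrho$ be the norm of the part of $x^{>n}$ other than $y^{n+1}$. The slow triads of generation $n+1$ preserve $\varrho$. So, while $|y^{n+1}|\le3\alpha$,
\[
\dot\varrho\le C\big(\alpha^2+\varrho^2+\rho(\alpha+\varrho)\big),
\]
and $\varrho\le\alpha$.

Third, $\dot W_i=O(\eps|X|^2+\rho)$, so $|W_i|$ stays near $2^{-1/2}$. The matrix $B$ of $y^{n+1}$ then has singular values in $[0.6,0.8]$ and derivative $o(1)$. By \eqref{xi}, $|\xi_{n+1}^-|\le\alpha/2$. Hence $|y^{n+1}|<3\alpha$, and (III) is a strict crossing.

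Now $|X|\ge\ell_n/2$. By these bounds, and (a) for the block $x^{<n+1}$, the error in the equation for $X$ is $o(\eps|X|)$. The unitary factor for $X$ has derivative $O(\eps(r_2+|X|^2)+\rho)$. This proves the claim. In particular $t'$ is continuous.

Put $F'=\im\qq_X(t')$. For $|\pi_n'|=r_2$, convergence to \eqref{slow} and \eqref{apriori} show that (I) occurs first, before $T_2/\eps$. So $F'$ is $o(1)$-close to the exit map of Lemma \ref{exit}, as Lemma \ref{degree} requires. By \eqref{cols} and \eqref{req}, $|\re\qq_X|\le CC_*^2M^{-2}+o(1)<\frac1{10}$. Thus $F'=0$ excludes (I).

\medskip\noindent\emph{Step 3: the next trigger.}
Let $\chi:\R\to[0,1]$ be continuous, equal to $0$ for $t\le\Lambda^{3/2}$ and to $1$ for $t\ge2\Lambda^{3/2}$. Put
\[
F''=\xi_{n+1}^+(t')-\chi(t')\,2^{-1/2}\alpha\,(1+\beta_{n+1},1-\beta_{n+1}).
\]
Suppose $|\mathsf s_{n+1}|=\nu^{1/3}$. By (c), $|Y^{n+1}|^2-|Z^{n+1}|^2\ge\frac12\nu^{2/3}$ along the whole orbit. By \eqref{xi}, the function $V=|\xi_{n+1}^+|^2-|\xi_{n+1}^-|^2$ satisfies
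\[
\dot V\ge2|y^{n+1}|^2\ge\max(|V|,\nu^{2/3})\qquad\text{on }[T_1/\eps,t'].
\]
As $|V|\le1$, we get $t'=O(\Lambda)$ and $\chi(t')=0$. Since $|Y^{n+1}|>|Z^{n+1}|$ at all times, $F''$ is homotopic through nonvanishing maps to $Y^{n+1}(t')$, and then, going back in time, to $\mathsf s_{n+1}$. So Lemma \ref{degree} applies to $F''$ too.

If $F'=F''=0$, then (I) and (III) are excluded, so (II) occurs. By \eqref{cone} this takes a time $t'\ge c\Lambda^2$. Hence $\chi(t')=1$. Taking for $t_{n+1}$ the original time which corresponds to $t'$, the bounds of Step 2 give \eqref{ind} for $n+1$. Lemma \ref{degree} now finishes the proof.
\end{proof}

\section{Construction of the set $\SS$}\label{set}

To each triad $\tau=(f_1,f_2;f_3)$ we attach three new labels $q_1,q_2,q_3$, its \emph{pumps}. Let $\CC$ be the set of all active modes and pumps, so $|\CC|=O(\Lambda)$. Put
\[
\hat\lambda_\tau=\lambda_\tau+\one_{q_1}+\one_{q_2}-\one_{q_3}\in\Z^\CC,
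\]
and let $\mathcal V$ be the real span of these vectors. The entries of a vector in $\mathcal V$ add up to zero. Each pump belongs to one triad, so an integer vector in $\mathcal V$ is an integer combination of the $\hat\lambda_\tau$.

Let $L$ be an integer which is at least a fixed positive power of $N$.

\begin{proposition}\label{geometry}
There are $R=\Lambda^{O(1)}$, sites $\SS=\{k_c\}_{c\in\CC}\subset\Z^2$ and anchors $h_c\in\Z^2\setminus0$ with the following properties. Write $\LL_c=\{k:k\cdot h_c=|h_c|^2\}$.
\begin{itemize}
\item[(i)] $k_c\in\LL_c$ and $|h_c|\le R$. For active modes $k_f=L^3v_f+h_f$ with $h_f\perp v_f$. For pumps $L\le|k_q|\le CL\Lambda^2$. Each $\hat\lambda_\tau$ is a resonance: $\sum_c\hat\lambda_{\tau,c}k_c=0$ and $\sum_c\hat\lambda_{\tau,c}|k_c|^2=0$.
\item[(ii)] The $|h_c|$ are distinct. The line of a pump is parallel to no other $\LL_c$. Distinct lines among the $\LL_c$ and the $h_c^\perp$ do not meet outside $\{|k|\le R\}$.
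\item[(iii)] If $c\ne c'$ and $k,k'\in\Z^2$ satisfy $|k|=|h_c|$, $|k'|=|h_{c'}|$ and $k-h_c=\pm(k'-h_{c'})$, then $k=h_c$.
\item[(iv)] Let $n$ be an integer vector supported on the six labels of a triad $\tau$, let $\SS_\tau$ be their sites, and put $k=\sum n_ck_c$.
\begin{itemize}
\item If $|n|_{\ell^1}\le5$ and $|k|^2=\sum n_c|k_c|^2$, then $k\in\SS_\tau\cup\{0\}$.
\item If $|n|_{\ell^1}\le6$, $|k|\le2R$, and either $k=0$ or $\sum n_c=0$, then $n\in\Z\hat\lambda_\tau$.
\end{itemize}
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The construction.} Identify $\Z^2$ with $\Z[\ii]$. Choose distinct integers $j_\tau\in[100,100+|\TT|]$. Put $\mathfrak g_\tau=(j_\tau+\ii)^2$ and $\mathsf r_\tau=\mathfrak g_\tau/|\mathfrak g_\tau|$. The $\mathsf r_\tau$ are rotations by distinct angles in $(0,0.02)$. For $f\in\FF$ let
\[
h_f=m_f\,\frac{\ii v_f}{|v_f|_\infty}\prod_{\tau\ni f}2|\mathfrak g_\tau|^2,\qquad m_f\in\{1,\dots,\mathsf H\},
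\]
where $\mathsf H$ is a large power of $\Lambda$. The product has at most three factors. Put $k_f=L^3v_f+h_f$. For a triad, define
\[
P=h_{f_1}+h_{f_2}-h_{f_3},\qquad Q=|h_{f_1}|^2+|h_{f_2}|^2-|h_{f_3}|^2,
\]
\[
k_{q_j}=P+\mathsf r_\tau(h_{f_j}-P)+L\mathfrak g_\tau\,v_{f_j}/|v_{f_1}|_\infty .
\]
Let $h_{q_j}$ be the orthogonal projection of $k_{q_j}$ on $\R\ii\mathsf r_\tau v_{f_j}$. The divisibility of the $h_f$ makes all these points integral.

By \eqref{triangle}, for every real $t$ the points $\kappa_j=tv_{f_j}+h_{f_j}$ satisfy
\[
\kappa_1+\kappa_2-\kappa_3=P,\qquad|\kappa_1|^2+|\kappa_2|^2-|\kappa_3|^2=Q .
\]
A rotation about the point $P$ preserves both identities. So they hold for the active triple and for the pump triple, and (i) follows. The directions of the lines are multiples of $\pi/4$, rotated by $\mathsf r_\tau$ in the case of pumps. Nonzero angles between them are at least $c\Lambda^{-2}$. This gives (ii), once the $|h_c|$ are distinct.

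\emph{Genericity.} Choose the $m_f$ independently and uniformly. Write $h_{f_j}=\mathfrak l_j\mathbf n_j$ with $\mathbf n_j$ a unit vector. The signed length of $h_{q_j}$ is the linear form
\[
\mathfrak l_j+P\cdot(\mathsf r_\tau\mathbf n_j-\mathbf n_j).
\]
Its coefficients in $\mathfrak l_1,\mathfrak l_2,\mathfrak l_3$ are within $0.02$ of those of $\mathfrak l_j$. It involves at least two variables, because the $\mathbf n_j$ are pairwise nonparallel. Two triads share at most one mode. Hence the signed lengths of all anchors are pairwise nonproportional linear forms in $(m_f)$. So $|h_c|=|h_{c'}|$ has probability $O(1/\mathsf H)$, and $(h_c,h_{c'})$ takes any given value with probability at most $\mathsf H^{-2}$.

If (iii) fails, then $|k-h_c|^2\pm2h_{c'}\cdot(k-h_c)=0$ with $k\ne h_c$. The direction of $h_{c'}$ is fixed, so $h_c$, $k$ and the sign determine $h_{c'}$. There are at most $\Lambda^C\mathsf H$ values of $h_c$. By the divisor bound each gives at most $\Lambda^C\mathsf H^{1/2}$ values of $k$. Thus (iii) fails with probability at most $\Lambda^C\mathsf H^{-1/2}$.

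We also require, for each triad, that $Q\ne\pm|P|^2$ and that $P$ be orthogonal to none of the $v_{f_j}$, $\mathsf r_\tau v_{f_j}$. These are nontrivial polynomial conditions of degree at most two, and each fails with probability $O(1/\mathsf H)$. So all the requirements can be met.

\emph{Proof of (iv).} Let $(n_1,n_2,n_3)$ and $(n_1',n_2',n_3')$ be the active and pump parts of $n$. Modulo $(1,1,-1)$ they are determined by $(a,b)=(n_1+n_3,n_2+n_3)$ and by the analogous $(a',b')$.

If $|k|\le2R$, all four numbers vanish. Then $k=(\sum n_c)P$ with $P\ne0$, which gives the second statement.

In the first statement, the terms of order $L^6|v_{f_1}|^2$ give $a^2+b^2=a+b$, so $a,b\in\{0,1\}$. Suppose $(a,b)\ne0$. Then $k=k_f+V$ for one of the three active modes, where $V=O(L\Lambda^C)$, and the energy identity gives $L^3v_f\cdot V=O(L^2\Lambda^C)$. So $v_f\cdot V=0$, and the term of order $L$ in $V$ gives $v_f\perp\mathsf r_\tau(a'v_{f_1}+b'v_{f_2})$. As $|a'|,|b'|\le5$, the argument of a nonzero $a'v_{f_1}+b'v_{f_2}$ is at distance $0$ or more than $0.1$ from $\frac\pi4\Z$. Hence $a'=b'=0$. Then $V\in\Z P$, so $V=0$ and $k=k_f$.

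Suppose $(a,b)=0$. The terms of order $L^2$ give $a',b'\in\{0,1\}$. If $(a',b')\ne0$, then $k=k_q+jP$ for a pump $q$, and the terms of order $L$ give $j=0$. Otherwise $k=jP$ and $j^2|P|^2=jQ$ with $|j|\le1$, so $j=0$.
\end{proof}

\section{Proof of Theorem \ref{cascade}}\label{proof}

We may assume $\kappa<1/2$. Fix $A\ge6s_0+20$ as in Proposition \ref{slider}, and put
\[
\eta=N^{-\theta},\qquad L=\lceil\eta^{-2}\rceil,\qquad\zeta=\eta^{2s_0+3},\qquad a_0=\zeta^4,
\]
with $\theta>0$ so small that $\zeta^7\ge N^{-\kappa/2}$. The zero mode, the anchors and the pumps will have sizes about $\rho$, $\eta$ and $\zeta$. The order $r$ of the normal forms is a large constant depending on $A$ and $\theta$. In this section $f\lesssim g$ means $f\le N^{o(1)}g$.

Let $d(N)=N^{o(1)}$ be the largest number of lattice points on a circle centred at $0$ of radius at most $2N^3$. We take $\rho$ comparable with $\rho_0=d(N)^{-4}e^{-\sqrt\Lambda}$, so \eqref{rho} holds. Put
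\[
\mu=p\rho^{2p},\qquad\Omega_k=\sqrt{|k|^4+2\mu|k|^2}=|k|^2+\mu+\mathsf f_{|k|^2}(\mu),\qquad|\mathsf f_n(\mu)|\le\mu^2/n .
\]
A frequency is \emph{low} if $|k|\le R$, and \emph{high} otherwise.

\begin{lemma}\label{nonres}
Let $\mu_0=\rho_0^{2p}$. There is $\mu\in[\mu_0,2\mu_0]$ such that $|\sum_nl_n\mathsf f_n(\mu)|\gtrsim1$ for all integer sequences with $\sum|l_n|\le r$ and $l_n\ne0$ for some $n\le R^2$.
\end{lemma}

\begin{proof}
First let $l\ne0$ be supported in $[1,M]$, $M\geq2$. Multiply $\sum l_n\mathsf f_n$ by the expressions obtained from it by changing the signs of the square roots. No factor vanishes identically, as the branch points $-n/2$ are distinct. The product is thus a nonzero polynomial in $\mu$, with integer coefficients and degree at most $2^r$. Each factor is $O(M)$. So, for $t<1$, the set where $|\sum l_n\mathsf f_n|\le t$ has measure at most $CM^Ct^{2^{-r}}$. Summing over $l$ and $M$, we find $\mu$ and $C_1=C_1(r)$ such that all these sums are at least $(\mu_0/M)^{C_1}$ in modulus.

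Put $M_1=\lceil R^2\rceil$ and $M_{j+1}=\lceil2r(M_j/\mu_0)^{C_1}\rceil$. A sequence $l$ as in the statement vanishes on $(M_j,M_{j+1}]$ for some $j\le r$. Then $|\sum l_n\mathsf f_n|\ge\frac12(\mu_0/M_j)^{C_1}\gtrsim1$.
\end{proof}

This fixes $\rho$.

\subsection{Normal form near a constant solution}

As in \cite{FGL,Wil}, write a solution of mass $\rho^2$ as
\[
u=e^{\ii\vartheta}\Big(\sqrt{\rho^2-\|w\|_{L^2}^2}+w\Big),\qquad w=\sum_{k\ne0}w_ke^{\ii k\cdot x}.
\]
Then $\dot w_k=\ii\partial H/\partial\bar w_k$, with $H$ expressed in $w$. Its quadratic part is
\[
\sum(|k|^2+\mu)|w_k|^2+\mu\re\sum w_kw_{-k}.
\]
A linear symplectic map $\mathrm{Id}+O(\mu)$, acting on each pair $(w_k,\bar w_{-k})$, turns it into $\sum\Omega_k|w_k|^2$. The terms of degree $j\geq3$ conserve momentum and have coefficients $O(\rho^{2p+2-j})$. By the binomial formula, up to $O(\mu\rho^{2p+2-j})$:
\begin{itemize}
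\item the coefficient of $w_aw_b\bar w_{a+b}$, $a\ne b$, is $p(p+1)\rho^{2p-1}$;
\item the quartic terms depending only on the actions are $\rho^{2p-2}\big(c_p\|w\|_{L^2}^4-\frac14p^2(p+1)\sum|w_k|^4\big)$, for a constant $c_p$;
\item a monomial $www\bar w\bar w\bar w$ with six distinct indices and zero momentum has coefficient $c_*=(p+1)p^2(p-1)^2\rho^{2p-4}$.
\end{itemize}

We keep only the modes $|k|\le N^3$ and the degrees up to $r$. The discarded terms are estimated in Lemma \ref{derive}. We use the usual Birkhoff procedure (see e.g.\ \cite{BG}). Chosen monomials are removed degree by degree, by time-one flows of polynomials whose coefficients are those to be removed divided by their divisors. A linear conservation law obeyed by all monomials is inherited at each step. By conservation of momentum, the largest coefficient of a Poisson bracket is at most $C$ times the product of the largest coefficients. For the same reason, with $\|w\|_\sigma=\sum|k|^\sigma|w_k|$, a homogeneous polynomial of degree $j$ with bounded coefficients has a vector field $\mathcal X$ with
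\begin{equation}\label{tame}
\|\mathcal X(w)\|_\sigma\le C_\sigma\|w\|_0^{j-2}\|w\|_\sigma,\qquad\|D\mathcal X(w)\|_{\ell^1\to\ell^1}\le C\|w\|_0^{j-2}.
\end{equation}

\emph{First step.} Remove the monomials with $\sum\pm|k|^2\ne0$. Their divisors are at least $1/2$, so the remaining coefficients of degree $j$ change by $O(\mu\rho^{2p+2-j})$.

\emph{Second step.} Remove the monomials which do not commute with $\sum|w_k|^2$. Their divisors are at least $\mu/2$. Remove also those which do not commute with one of the low \emph{superactions} $\sum_{|k|^2=n}|w_k|^2$, $n\le R^2$, using Lemma \ref{nonres}. Call the resulting polynomial $H^{(2)}$. It is even, and its coefficients of degree at least four are $\lesssim1$.

The cubic terms removed in the second step are $g\,w_aw_b\bar w_{a+b}+\text{c.c.}$ with $a\perp b$. Each has divisor $\mu(1+O(\mu))$. Its contribution to the quartic action terms is
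\[
\frac{|g|^2}\mu(1+O(\mu))\big(|w_a|^2|w_b|^2-|w_{a+b}|^2(|w_a|^2+|w_b|^2)\big),
\]
and brackets of different cubic terms give no action terms. Put $\varpi=\frac12p(p+1)\rho^{2p-2}$. Up to $O(\mu\varpi)$ in each coefficient, the quartic action terms of $H^{(2)}$ are therefore
\begin{equation}\label{quartic}
c_p\rho^{2p-2}\|w\|_{L^2}^4-\frac{p\varpi}2\sum_k|w_k|^4-(2p+2)\varpi\sum_{\{k,h\}}\sigma(k,h)|w_k|^2|w_h|^2 ,
\end{equation}
where $\sigma(h,h)=0$ and, for $k\ne h$,
\[
\sigma(k,h)=1_{h\perp k-h}+1_{k\perp k-h}-1_{k\perp h}.
\]
Write $\sigma(k)=(\sigma(k,h_c))_c\in\Z^\CC$. By Proposition \ref{geometry}(ii), for high $k$,
\begin{equation}\label{sign}
\sigma(k)=\one_c\ \text{ if }k\in\LL_c,\qquad\sigma(k)\text{ has no positive entry if }k\notin\textstyle\bigcup_c\LL_c .
\end{equation}

\subsection{Symplectic reduction}

The superactions $J_c=\sum_{|k|=|h_c|}|w_k|^2$ commute with $H^{(2)}$. We eliminate the anchors by setting
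\[
w_{h_c}=e^{\ii\vartheta_c}\Big(J_c-\sum_{|k|=|h_c|,\,k\ne h_c}|z_k|^2\Big)^{1/2},
\]
$w_k=e^{\ii\vartheta_c}z_k$ for the other $k$ on the \emph{anchor circle} $|k|=|h_c|$, and $w_k=z_k$ elsewhere. This change is symplectic, and $H^{(2)}$ does not depend on the $\vartheta_c$. Fix $J_c=\eta^2I_c$ with $I_c\in[\frac14,2]$, and expand in $z$ up to degree $r$. The coefficients of degree $j\ge3$ are $\lesssim\eta^{4-j}$.

Put $\tilde k=k-h_c$ on the circle of $h_c$, and $\tilde k=k$ elsewhere. Every monomial that occurs is \emph{admissible}, in the following sense:
\begin{itemize}
\item $\sum\pm\tilde k=0$;
\item $\sum\pm1=0$ and $\sum\pm|k|^2=0$ over the high factors;
\item $\sum\pm1=0$ on each low circle which is not an anchor circle.
\end{itemize}
Poisson brackets preserve admissibility. For admissible polynomials, the bracket bound and \eqref{tame} hold with a loss $\Lambda^C$.

No admissible monomial is linear. By Proposition \ref{geometry}(iii), and since $k+k'=2h_c$ has only the trivial solution on the circle of $h_c$, the quadratic part is exactly diagonal. Write it as $\sum\omega_k|z_k|^2$. By \eqref{quartic},
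\begin{equation}\label{freq}
\omega_k=\omega_k^0-\varpi\eta^2\big(l(k)\cdot I+O(\rho^3)\big).
\end{equation}
Off the anchor circles, $\omega_k^0-\Omega_k$ is independent of $k$ and $l(k)=(2p+2)\sigma(k)$. On the circle of $h_c$,
\[
\omega_k^0=0,\qquad l(k)=(2p+2)(\sigma(k)-\sigma(h_c))-p\one_c .
\]

A factor $z_k$ or $\bar z_k$ is \emph{external} if $k\notin\SS$. An admissible monomial of degree between $3$ and $r$ is \emph{critical} if it has no external factor, or one, or two which are both conjugated or both unconjugated. Its \emph{weight} is $l=\sum\pm l(k)$, summed over all its factors. By \eqref{freq} its divisor is
\begin{equation}\label{divisor}
\sum_{\text{high}}\pm\mathsf f_{|k|^2}-\varpi\eta^2\big(l\cdot I+O(\rho^3)\big).
\end{equation}

There are at most $\Lambda^Cd(N)\le\rho^{-1/2}$ critical monomials. Indeed, fix all factors except the high external ones. A single remaining index is then determined. For two remaining indices, $k+k'$ and $|k-k'|$ are determined.

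We choose $I^0\in\mathcal V^\perp$ at random. As coordinates on $\mathcal V^\perp$ take all entries except those of the pumps $q_3$, independent and uniform in $[0.9,1.1]$. The other entries then lie in $[0.5,1.5]$. If $l\notin\mathcal V$, then $l\cdot I^0$ is a nonzero integer linear form in these coordinates. It is within $\rho$ of a given number with probability at most $10\rho$. So we can fix $I^0$ such that, for all
\begin{equation}\label{iota}
I=I^0+\rho^2\sum_\tau\iota_\tau\one_{q_3(\tau)},\qquad\iota\in[-1,1]^\TT,
\end{equation}
every critical monomial with weight outside $\mathcal V$ has divisor at least $\frac12\rho\varpi\eta^2\gtrsim\eta^2$ in modulus.

\emph{Third step.} Remove these monomials. The generating polynomials have coefficients $\lesssim\eta^{2-j}$ in degree $j$. The resulting Hamiltonian $H^{(3)}$ again has coefficients $\lesssim\eta^{4-j}$. Everything depends continuously on $\iota$.

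\begin{lemma}\label{structure}
The polynomial $H^{(3)}$ has the following properties.
\begin{itemize}
\item[(i)] For a monomial without external factors, the vector $n\in\Z^\CC$ of signed multiplicities lies in $\mathcal V$.
\item[(ii)] No monomial has exactly one external factor. A critical monomial with two external factors has at least two active factors.
\item[(iii)] The monomial $z_{f_1}z_{f_2}z_{q_3}\bar z_{f_3}\bar z_{q_1}\bar z_{q_2}$ of a triad $\tau$ has coefficient $c_\tau=c_*(1+o(1))$. Here $z_c$ stands for $z_{k_c}$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a critical monomial of $H^{(3)}$. We may assume that its external factors are conjugated. By \eqref{sign}, its weight is
\[
(2p+2)n-\sum_{\text{external}}l(k)=\sum_\tau e_\tau\hat\lambda_\tau,\qquad e_\tau\in\Z .
\]
This gives (i).

Reduce modulo $2p+2$. The left side has at most two nonzero entries. An $e_\tau\not\equiv0$ would give three, at the pumps of $\tau$. So the left side vanishes modulo $2p+2$. As $p\not\equiv0$ and $2p\not\equiv0$, no external factor lies on an anchor circle. By admissibility all external factors are then high, and their number is $\sum n_c$.

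The entries of the weight add up to zero. By \eqref{sign}, each external index therefore lies on some $\LL_c$, and $n$ is congruent modulo $\mathcal V$ to the sum of the corresponding $\one_c$. For one external index, conservation of momentum gives $k=k_c$, which is absurd. For two, we get
\[
k+k'=k_c+k_{c'},\qquad|k|^2+|k'|^2=|k_c|^2+|k_{c'}|^2,\qquad k\in\LL_c\setminus\{k_c\},\quad k'\in\LL_{c'} .
\]
So $c\ne c'$ and the two lines are parallel. Hence $c,c'$ are active and $v_c\parallel v_{c'}$. By \eqref{triangle},
\[
\sum_{f\in\FF}n_fv_f=v_c+v_{c'},\qquad\sum_{f\in\FF}n_f|v_f|^2=|v_c|^2+|v_{c'}|^2 .
\]
This is impossible with no active factor, and with one it would force $v_c\perp v_{c'}$. This proves (ii).

After the first step the coefficient in (iii) is $c_*(1+O(\mu))$. Consider the monomials of degree at most six which occur in the second and third steps. By Proposition \ref{geometry}(iv), none has exactly one factor outside $\SS_\tau$. (In the third step, the second part of (iv) covers a factor on an anchor circle.) Those with all factors in $\SS_\tau$ have $n\in\Z\hat\lambda_\tau$ and are not removed. So up to degree six the generating polynomials vanish to second order on the subspace of the modes $\SS_\tau$, and they do not change the restriction of the Hamiltonian to it. The reduction changes the coefficient by $\lesssim\eta^2$.
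\end{proof}

\subsection{The approximation lemma}

Given $\iota$ and a point of $\Pi$, define an initial datum in the final variables as follows. The anchors have $J_c=\eta^2I_c$, with $I$ as in \eqref{iota}, and $\vartheta_c=0$. The active modes are given by \eqref{datum}, and the external modes vanish. For each triad, $z_{q_1}=z_{q_2}=\zeta$, and $z_{q_3}$ is determined by $\ii c_\tau z_{q_3}=-\zeta g_\tau$. Undoing all changes of variables, with $\vartheta=0$, gives a trigonometric polynomial $u(0)$.

By \eqref{tame}, each normal form transformation changes $\|\cdot\|_\sigma$ by a factor $1+o(1)$, and differs from the identity by a map which is $o(1)$-Lipschitz in $\ell^1$. This holds where $\|w\|_0\lesssim\eta$, respectively $\|z\|_0\lesssim\zeta$. All sites satisfy $|k_c|\le N^2$. Hence $\|u(0)\|_{H^\sigma}\le C_\sigma N^{2\sigma}$ for every $\sigma$, and
\begin{equation}\label{small}
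\|u(0)-\rho\|_{H^{s_0}}\lesssim\eta+\zeta L^{s_0}+a_0L^{3s_0}+\nu^{1/3}N^{2s_0}\lesssim\eta .
\end{equation}

Let $\mathbf J$ be the vector of pump actions. By Lemmas \ref{comb} and \ref{structure}, the restriction of $H^{(3)}$ to the modes $\SS$ is
\begin{equation}\label{restricted}
\mathsf h_0(\mathbf J)+\sum_{f\in\FF}\mathsf h_f(\mathbf J)|z_f|^2+2\re\sum_\tau c_\tau z_{f_1}z_{f_2}z_{q_3}\bar z_{f_3}\bar z_{q_1}\bar z_{q_2}+\mathcal R .
\end{equation}
Each monomial of $\mathcal R$ has either at least four active factors, or three active and at least five pump factors. It never has exactly one factor in a block. Along the solution of \eqref{nls} put
\[
x_f=z_f\,e^{-\ii\int_0^t\mathsf h_f},\qquad G_\tau=\ii\zeta^{-3}c_\tau z_{q_3}\bar z_{q_1}\bar z_{q_2}\,e^{\ii\int_0^t(\mathsf h_{f_1}+\mathsf h_{f_2}-\mathsf h_{f_3})}.
\]

\begin{lemma}\label{derive}
There is a map $D$ as in Proposition \ref{slider} such that, where $D=0$, the pair $(x,G)$ is an approximate orbit in the time $\zeta^3t$. In the range \eqref{range}, the external modes $z^{\rm ext}$ satisfy $\|z^{\rm ext}\|_{\ell^2}\le N^{-2A}$.
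\end{lemma}

\begin{proof}
In the range \eqref{range}, the time $t$ of \eqref{nls} is at most $N^2$, and $\int|x|^2dt\le\Lambda^5\zeta$. We argue by continuity. Assume that $\|z^{\rm ext}\|_{\ell^2}\le N^{-2A}$, and that the $J_c$ and the pump actions stay within a factor $2$ of their initial values.

\emph{Discarded terms.} Proposition \ref{upper} gives $\|u(t)\|_{H^\sigma}\le C_\sigma N^{2\sigma}$. So the modes $|k|>N^3$ have $\ell^1$ norm $O(N^{3-\sigma})$ for every $\sigma$. By \eqref{tame}, the remainders of degree above $r$ contribute $\lesssim\eta^r$ to the vector field in the first two steps, and $\lesssim\eta^3(\zeta/\eta)^r$ in the reduction and the third step. Take $r$ and $\sigma$ large. Then the $J_c$ vary by $O(N^{-4A})$, and $z$ solves the equations of $H^{(3)}$, with frozen $J_c$, up to an error $O(N^{-3A})$ in $\ell^1$.

\emph{External modes.} Monomials whose only external factors are $z_k\bar z_{k'}$ commute with $\|z^{\rm ext}\|_{\ell^2}^2$. Also $\|z^{\rm ext}\|_{\ell^1}\le CN^3\|z^{\rm ext}\|_{\ell^2}$. By Lemma \ref{structure}(ii),
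\[
\tfrac d{dt}\|z^{\rm ext}\|_{\ell^2}\lesssim|x|^2\|z^{\rm ext}\|_{\ell^2}+N^9\|z^{\rm ext}\|_{\ell^2}^2+N^{-3A}.
\]
Hence $\|z^{\rm ext}\|_{\ell^2}\lesssim N^{2-3A}$, which improves the assumption. The modes in $\SS$ solve the equations of \eqref{restricted} up to $O(N^{-3A})$.

\emph{Property (c).} Let $e_\tau$ be the increment of $|z_{q_1}|^2$. By Lemma \ref{structure}(i), the vector of actions of $\SS$ changes by $\sum e_\tau\hat\lambda_\tau+O(N^{-2A})$. This gives (c), and hence \eqref{extent}. So the pump actions change by $O(\Lambda^2a_0^2)$. This closes the continuity argument and gives the first part of (b). Let $\mathbf J^*$ be the value of $\mathbf J$ which corresponds to $e_\tau=e_\tau^*$. Then $\mathbf J=\mathbf J^*+O(|x|^2+a_{n_*}^2)$ in each component.

\emph{Property (a).} The third term of \eqref{restricted} gives exactly the triad terms. In the time $\zeta^3t$, the contribution of $\mathcal R$ to a block $\mathcal B$, or to $\mathcal B=\FF$, is
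\[
\lesssim\zeta^{-3}\big(\eta^{-4}\zeta^5+|x|\big)|x||x_{\mathcal B}|\lesssim\eta^2|x||x_{\mathcal B}| .
\]
This is less than $\rho|x||x_{\mathcal B}|$.

\emph{Property (b).} For a pump, $\dot z_q/z_q-\ii\partial_q\mathsf h_0(\mathbf J)$ is $\lesssim|x|^2+N^{-2A}$. Put
\[
\Theta_\tau=\sum_f\hat\lambda_{\tau,f}\mathsf h_f(\mathbf J^*)+\sum_q\hat\lambda_{\tau,q}\partial_q\mathsf h_0(\mathbf J^*),\qquad D_\tau=\Theta_\tau-\zeta^3\Delta_\tau .
\]
The derivatives of $\mathsf h_f$ and $\partial_q\mathsf h_0$ are $\lesssim1$. So $|\dot G_\tau/G_\tau+\ii\Theta_\tau|\lesssim|x|^2+a_{n_*}^2$. After division by $\zeta^3$, this is (b) when $D_\tau=0$.

Finally $|\mathsf f_{|k_c|^2}|\le L^{-2}\le\eta^4$. So \eqref{freq} and \eqref{iota} give
\[
D_\tau=(2p+2)\varpi\eta^2\rho^2\big(\iota_\tau+O(\rho)\big),
\]
which has the required signs. Continuity in the parameters follows from continuous dependence for \eqref{nls}.
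\end{proof}

\subsection{Conclusion}

Take the solution selected by Proposition \ref{slider}. It reaches the last generation at a time
\[
T\le\zeta^{-3}\Lambda^3/a_{n_*}\le2\Lambda^3\zeta^{-7}N\le N^{1+\kappa}.
\]
Let $k$ be the site of $X_{11}^{n_*}$, so that $|k|\ge L^3N$.

To return to the Fourier coefficients of $u$, compare $z(T)$ with the point $z^\flat$ obtained by setting its active and external modes to zero, keeping $J_c$, $\vartheta_c$ and $\vartheta$. Their difference has $\ell^1$ norm at most $4a_{n_*}$, and its entry at $k$ has modulus at least $\frac34a_{n_*}$. The normal form maps and the linear diagonalization differ from the identity by $o(1)$-Lipschitz maps. Undoing the reduction leaves the high entries unchanged and at most doubles the $\ell^1$ distance. As in \eqref{small}, the function which corresponds to $z^\flat$ is bounded in $H^2$, so its coefficient at $k$ is $O(N^{-2})=o(a_{n_*})$. Therefore
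\[
|\hat u(T,k)|\ge\tfrac12a_{n_*}\ge N^{-1-\kappa}.
\]
Since $\rho\to0$, this and \eqref{small} prove Theorem \ref{cascade} for $\psi=0$.

For $\psi=\psi_0e^{\ii j\cdot x}\ne0$, let $Q=\lceil(|\psi_0|/\rho)^p\rceil=N^{o(1)}$. The function $Q^{1/p}u(Q^2t,Qx)$ solves \eqref{nls}. By \eqref{small}, its datum tends to the constant $|\psi_0|$ in $H^{s_0}$. A constant phase and a Galilean transformation turn this constant into $\psi$. These operations shorten the time, enlarge the coefficient and move it to the frequency $Qk+j$. This completes the proof of Theorem \ref{cascade}.\qed

\begin{proof}[Proof of Theorem \ref{main}]
Let $0<\kappa<s-1$. Theorem \ref{cascade}, applied with $\max(s_0,2)$, gives $\|u(T)\|_{H^s}\ge N^{s-1-\kappa}$. So $T(K)\le CK^{(1+\kappa)/(s-1-\kappa)}$ for large $K$. Proposition \ref{upper} gives $K\le C(1+T(K))^{s-1+\kappa}$. Let $\kappa\to0$.
\end{proof}

\appendix
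\section{Proof of Proposition \ref{upper}}

We use two standard facts from \cite{Bou93}. The first is the Strichartz estimate: for $f$ with frequencies $O(M)$ and every $\kappa>0$,
\[
\|e^{-\ii t\Delta}f\|_{L^4([0,2\pi]\times\T^2)}\le C_\kappa M^\kappa\|f\|_{L^2}.
\]
The second is the subcritical local theory in Bourgain's spaces. There are $b>1/2$ and $t_*>0$, depending only on $p,s,E$, such that on each interval $|t-t_0|\le t_*$ the solution agrees with a function, still called $u$, satisfying $\|u\|_{X^{\sigma,b}}\le C\|u(t_0)\|_{H^\sigma}$ for $\sigma\in\{1,s\}$.

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $Q\ge1$ put
\[
m(k)=Q^{2-2s}|k|^{2s}\chi(|k|/Q),\qquad F(t)=1+\sum_km(k)|\hat u(t,k)|^2 .
\]
The $H^1$ bound gives $Q^{2-2s}\|u\|_{H^s}^2\le CF$. The increment $F(t)-F(t_0)$ is the time integral of a $(2p+2)$-linear form whose multiplier is a constant times $\sum\pm m(k_j)$, on $\sum\pm k_j=0$. Split the factors into dyadic pieces of sizes $M_1\ge M_2\ge\dots$, with $X^{0,b}$ norms $c_{M_j}$. Only $M_2\ge cM_1\ge c^2Q$ contributes. We claim that each term is at most
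\begin{equation}\label{dyadic}
CQ^{2-2s}M_1^{2s-1+\kappa}c_{M_1}c_{M_2}\prod_{j\ge3}M_jc_{M_j}.
\end{equation}

Suppose first that $M_3$ is comparable with $M_1$, or that the two highest factors have opposite signs. Then the multiplier is $O(Q^{2-2s}M_1^{2s-1}M_3)$. As $b>1/2$, each factor is an absolutely convergent superposition of modulated free waves. For such waves the time integral is $O((1+|\Omega-\Omega_0|)^{-1})$, where $\Omega=\sum\pm|k_j|^2$ and $\Omega_0$ is fixed. Summing over the integers $|\Omega|\le CM_1^2$ costs $C\log(2M_1)$. For fixed $\Omega$, the sum of the moduli of the terms is a space-time Fourier coefficient of a product of free waves. Estimate four of them in $L^4$, and the others in $L^\infty$ by Bernstein's inequality. This gives \eqref{dyadic}.

In the remaining case the multiplier is $O(Q^{2-2s}M_1^{2s})$ and $|\Omega|\ge cM_1^2$. Split each factor at a modulation which is a small multiple of $M_1^2$. If all modulations are low, the time integral gains $M_1^{-2}$. Otherwise one factor has $L^2_{t,x}$ norm at most $CM_1^{-1}c_{M_j}$, and the others are bounded in $L^\infty_tL^2_x$ by their $c_{M_j}$. In both situations Young's inequality, with the two highest factors in $\ell^2$ and the others in $\ell^1$, gives \eqref{dyadic}.

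We have $\sum_{M\le M_1}Mc_M\le C\log(2M_1)$. Summing \eqref{dyadic}, for small $\kappa$, yields
\[
|F(t)-F(t_0)|\le CQ^{-1+2\kappa}F(t_0),\qquad|t-t_0|\le t_* .
\]
Hence $F(t)\le CF(0)$ for $|t|\le Q^{1-2\kappa}$. For these times $\|u(t)\|_{H^s}\le C(Q^{s-1}+\|u(0)\|_{H^s})$. Choose $Q=(1+|t|)^{1/(1-2\kappa)}$ and rename $\kappa$.\qed

\end{document}
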